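\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\hY}{\widehat Y}

\title[Conics and geodesic symmetries]{Conics, Geodesic Symmetries and the LeBrun--Salamon Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{positive quaternionic--K\"ahler manifolds, twistor spaces, symplectic cones, rational curves, symmetric spaces}

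\begin{document}
\begin{abstract}
We give a short proof of the theorem, due to OpenAI and to Hu, Liu and Wan, that the Wolf spaces are the only compact positive quaternionic--K\"ahler manifolds of dimension at least eight. The conics through a very general point of the twistor space determine a contact vector field, and the flow of its real part yields a geodesic symmetry. No classification theorem for Fano or contact manifolds is used.
\end{abstract}
\maketitle

\section{Introduction}

A Riemannian manifold of dimension $4n\ge8$ is \emph{positive quaternionic--K\"ahler} if its holonomy lies in $\mathrm{Sp}(n)\mathrm{Sp}(1)$ and its scalar curvature is positive. The compact, simply connected, irreducible symmetric spaces of this kind are the \emph{Wolf spaces} \cite{Wolf65}. LeBrun and Salamon conjectured that there are no other compact examples \cite{LS94}.

The conjecture was proved in 2026 by OpenAI \cite{OpenAI} and by Hu, Liu and Wan \cite{HLW}. Simplified proofs were then given by the latter authors \cite{HLW2} and by Fu \cite{Fu}. All four arguments use the structure theory of contact Fano manifolds to identify the twistor space with an adjoint variety, from which the metric is then recovered. Here we construct the geodesic symmetries directly.

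Varieties are complex. A \emph{rational curve} in a projective manifold $Y$ is a nonconstant morphism $f:\Pp^1\to Y$. It is \emph{free} if $f^*T_Y$ is globally generated, and \emph{very free} if $f^*T_Y(-1)$ is.

Let $(X^{4n},g)$ be compact, connected and positive quaternionic--K\"ahler. Its twistor space is a bundle of two-spheres $\varpi:Y\to X$. We rely on the following classical facts.

\begin{enumerate}
\item[(A)] \emph{The twistor space} \cite{Salamon82,LeBrun95}. The space $Y$ is a simply connected projective manifold of dimension $2n+1$. It has a holomorphic contact form $\theta:T_Y\to L$, where $L$ is ample and $\det T_Y\simeq L^{\otimes(n+1)}$. Every fibre $C$ of $\varpi$ is a complex submanifold, with
\[
N_{C/Y}\simeq\OO(1)^{\oplus2n},\qquad \theta:T_C\xrightarrow{\sim}L|_C .
\]
The fibrewise antipodal map $\sigma$ is antiholomorphic and preserves $D=\ker\theta$.

\item[(B)] \emph{Killing fields} \cite[Section~6]{Salamon82}, \cite{NT87}. A one-parameter group of biholomorphisms of $Y$ that preserves $D$ and commutes with $\sigma$ covers a one-parameter group of isometries of $X$.

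\item[(C)] \emph{Free curves} \cite[Sections~II.1 and II.3]{Kollar96}. The rational curves $f$ in $Y$ of a given \emph{degree} $\deg f^*L$ form a quasi-projective scheme, in which the free curves and the very free curves form open subsets. At a free curve $f$ this scheme is smooth, with tangent space $H^0(f^*T_Y)$. If $z\in Y$ is \emph{very general}, that is, outside a suitable countable union of proper subvarieties, then all rational curves through $z$ are free.

\item[(D)] \emph{Stable reduction} \cite[Section~4.2]{FP97}. An algebraic family of rational curves in $Y$ over a punctured smooth curve extends across the puncture, after a finite base change, to a flat family of stable maps. The new fibre is a nodal tree of projective lines, in which each contracted component contains at least three nodes.
\end{enumerate}

From these facts we deduce the conjecture, in the form of \cite[Theorem~1.1]{HLW}.

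\begin{theorem}\label{thm:main}
For $n\ge2$, every compact connected positive quaternionic--K\"ahler manifold $(X^{4n},g)$ is homothetic to a Wolf space.
\end{theorem}

The proof takes place on the symplectic cone $\hY$ over $Y$. A rational curve of degree two, or \emph{conic}, lifts to a homogeneous map $\C^2\setminus\{0\}\to\hY$, and the contact form pulls back to $s\,(u\,dv-v\,du)$ for a number $s$. The conics through a very general point $z$ turn $s$ into a multivalued function on $\hY$. Let $m\in\{1,2\}$ be the least degree of a rational curve through $z$. We show that $s^{2/m}$ has bounded derivatives, and is therefore linear, on the cone over any rational curve of degree $m$. This forces $s^2$ to be a global section of $L$. Its Hamiltonian vector field and the conjugate field generate an action of $\mathrm{SL}_2$ on the normal bundle of the twistor fibre through $z$. The element $-I$ gives the geodesic symmetry at $\varpi(z)$.

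\begin{remark}
Two central ideas are taken from the earlier proofs. First, the vector $s\zeta$ below is the contracted two-point tensor of \cite{OpenAI,HLW}, and Lemma~\ref{lem:bound} is a one-parameter form of its extension across nodal conics \cite[Section~5]{OpenAI}, \cite[Proposition~3.3]{HLW}. Second, descent by restriction to test curves, used in Proposition~\ref{prop:descent}, is the method of \cite[Section~6]{OpenAI} and \cite[Section~3]{Fu}. Fu traces this method to Hwang and Hwang--Mok, and the use of two-pointed twistor conics to Wi\'sniewski. The cone $\hY$ is Swann's bundle \cite{Swann91}, and the last step is modelled on Wolf's construction of his spaces from a highest root \cite{Wolf65}.

The simplification comes from three changes.
\begin{enumerate}
\item The identity \eqref{eq:ds} replaces the theory of contact lines and minimal rational tangents. It applies equally when $m=2$, so even the existence of lines is not needed.
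\item Pairing a line with its conjugate (Lemma~\ref{lem:test}) makes the descent work for every Picard group. Together with (1), this removes the reduction to $\Pic(Y)=\mathbb Z[L]$, which rests on theorems of Kebekus--Peternell--Sommese--Wi\'sniewski, Mori and Kobayashi--Ochiai.
\item A single vector field gives the symmetry at a point. We therefore need no proof that $Y$ is homogeneous, no jets along the diagonal, no recognition theorem for adjoint varieties, and no uniqueness theorem for the metric.
\end{enumerate}
The last two changes use the twistor fibration and $\sigma$. Thus we do not reprove the classification of all contact Fano manifolds obtained in \cite{OpenAI,HLW2,Fu}.
\end{remark}

\section{Conics in the symplectic cone}\label{sec:cone}

Let $\hY$ be the complement of the zero section in $L^{-1}$. Sections of $L$ are the functions on $\hY$ that are homogeneous of degree one. In the same way, $\theta$ is a one-form $\vartheta$ on $\hY$ that is homogeneous of degree one and vanishes on the fibres of $\hY\to Y$. The contact condition says that $\Omega=d\vartheta$ is symplectic.

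Put $V=\C^2\setminus\{0\}$, with coordinates $(u,v)$. A rational curve $f$ of degree $d$ lifts to a morphism $F:V\to\hY$ that is homogeneous of degree $d$, and the lift is unique up to a scalar. Suppose that $d=2$. The coefficients of $F^*\vartheta$ are then homogeneous of degree one, hence linear, and $F^*\vartheta$ annihilates $u\partial_u+v\partial_v$. So there is a number $s(F)$ with
\begin{equation}\label{eq:s}
F^*\vartheta=s(F)\,(u\,dv-v\,du).
\end{equation}
It satisfies $s(F\circ M)=\det(M)\,s(F)$ for $M\in\mathrm{GL}_2(\C)$.

Fix a very general point $z\in Y$, and let $C$ be the twistor fibre through it. Choose an isomorphism $f_0:\Pp^1\to C$ such that
\begin{equation}\label{eq:real}
f_0[1:0]=z,\qquad \sigma(f_0[u:v])=f_0[-\bar v:\bar u].
\end{equation}
By (A), $f_0$ is a very free conic and has a lift $F_0$ with $s(F_0)=1$. Put $\hat z=F_0(1,0)$.

Consider the space of very free conics $f$ with $f[1:0]=z$, and let $Q$ be its connected component containing $f_0$. By (C), $Q$ is a smooth irreducible quasi-projective variety. Its tangent space at $f$ consists of the sections of $f^*T_Y$ vanishing at $[1:0]$. Thus
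\[
\dim Q=h^0(f^*T_Y(-1))=\deg f^*T_Y=2n+2=\dim\hY .
\]
We identify $f\in Q$ with its unique lift $F$ satisfying $F(1,0)=\hat z$. These lifts form an algebraic family, because the pullback of $L$ to $Q\times\Pp^1$ is trivial along $Q\times\{[1:0]\}$ and hence is the pullback of $\OO_{\Pp^1}(2)$. In particular, $s$ is a regular function on $Q$. Define
\[
e(F)=F(0,1)\in\hY,\qquad \zeta(F)=\partial_uF(0,1)\in T_{e(F)}\hY .
\]
The substitutions $(u,v)\mapsto(u+cv,\lambda v)$ form a connected group, so they preserve $Q$. Writing $(\lambda\cdot F)(u,v)=F(u,\lambda v)$ for $\lambda\in\C^*$, we have
\begin{equation}\label{eq:weights}
e(\lambda\cdot F)=\lambda^2e(F),\qquad s(\lambda\cdot F)=\lambda\,s(F).
\end{equation}

\begin{lemma}\label{lem:ds}
The morphism $e:Q\to\hY$ is \'etale, and
\begin{equation}\label{eq:ds}
2\,ds=\Omega\bigl(\zeta,de(\,\cdot\,)\bigr).
\end{equation}
\end{lemma}
\begin{proof}
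Since $f^*T_Y(-1)$ is globally generated, the map $f\mapsto f[0:1]$ from $Q$ to $Y$ is a submersion. By \eqref{eq:weights}, the image of $de$ also contains the fibre direction of $\hY\to Y$. So $e$ is a submersion between manifolds of equal dimension.

Let $F_t$ be a holomorphic path in $Q$, and put $\Psi(t,u,v)=F_t(u,v)$. By \eqref{eq:s} and homogeneity,
\[
\Psi^*\vartheta=s(F_t)(u\,dv-v\,du)+(c_0u^2+c_1uv+c_2v^2)\,dt,
\]
where the $c_i$ are functions of $t$. Write $\dot s$ for the derivative of $s(F_t)$. Taking the exterior derivative and contracting with $\partial_t$ gives
\[
(\Psi^*\Omega)(\partial_t,\cdot)
=\dot s\,(u\,dv-v\,du)-(2c_0u+c_1v)\,du-(c_1u+2c_2v)\,dv .
\]
The left side vanishes at $(u,v)=(1,0)$, because $F_t(1,0)$ is constant. Hence $c_1=\dot s$. The coefficient of $du$ at $(u,v)=(0,1)$ now gives $\Omega(\partial_tF_t(0,1),\zeta)=-2\dot s$, which is \eqref{eq:ds}.
\end{proof}

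\section{Degenerations and curves of least degree}\label{sec:linear}

Let $m$ be the least degree of a rational curve through $z$. Since $L$ is ample and $f_0$ is a conic, $m$ is $1$ or $2$. By an \emph{arc} in a variety we mean a morphism to it from $T\setminus\{0\}$, where $T$ is a smooth algebraic curve and $0\in T$. We write $t$ for a local parameter at $0$. Tangent vectors to $\hY$ are measured in any fixed Hermitian metric.

\begin{lemma}\label{lem:bound}
Let $F_t$ be an arc in $Q$ such that $e(F_t)$ converges in $\hY$ as $t\to0$. Then $s(F_t)^{2-m}\zeta(F_t)$ stays bounded as $t\to0$.
\end{lemma}
\begin{proof}
We first put the family in a normal form. After a base change, (D) extends it to a family $\mathcal C\to\Delta$ over a small disc, with a map $f:\mathcal C\to Y$. The ends of the central tree are not contracted, and the total degree is two. A contracted component would force at least three ends, so there is none. The central fibre is therefore smooth, or consists of two components of degree one. Its image contains $z$, so the second case occurs only if $m=1$.

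On every fibre, $f^*L$ is very ample with $h^0=3$ and $h^1=0$. It therefore embeds $\mathcal C$ in $\Pp^2\times\Delta$ as a family of plane conics, of rank three for $t\ne0$ and of rank at least two for $t=0$. Complete the square in the equation, shrink $\Delta$, and replace $t$ by $t^2$. The cone over $\mathcal C$ becomes
\[
S=\{(p,t)\in(\C^3\setminus\{0\})\times\Delta:\ p_0p_2=\varepsilon^2p_1^2\},
\qquad \varepsilon=t^k,
\]
where $k\ge0$, and $k=0$ exactly when the central fibre is smooth. Since $f^*L=\OO(1)$, the map $f$ lifts to a holomorphic map $S\to\hY$, written $(p,t)\mapsto\Phi_t(p)$, that is homogeneous of degree one in $p$. Locally this map extends holomorphically to $\C^3\times\Delta$. Hence $d\Phi_t$ is bounded on compact subsets of $S$, with respect to the Euclidean metric of $\C^3$.

For $t\ne0$ put
\[
\nu_t(u,v)=(\varepsilon u^2,\ uv,\ \varepsilon v^2),\qquad H_t=\Phi_t\circ\nu_t .
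\]
The maps $F_t$ and $H_t$ lift two parametrizations of the same conic. Thus $F_t(u,v)=H_t(ua+vb)$ for a basis $a,b$ of $\C^2$ depending on $t$. Put $A=\nu_t(a)$ and $B=\nu_t(b)$, so that $\Phi_t(A)=\hat z$ and $\Phi_t(B)=e(F_t)$. By homogeneity, the norm of $\Phi_t(p)$ in $L^{-1}$ is comparable to $|p|$, uniformly for small $t$. It follows that $(A,t)$ and $(B,t)$ stay in a compact subset of $S$. With $\delta=a_1b_2-a_2b_1$, we have
\begin{equation}\label{eq:szeta}
s(F_t)=\delta\,s(H_t),\qquad \zeta(F_t)=(d\Phi_t)_B(w),
\end{equation}
where
\[
w=(d\nu_t)_b(a)=(2\varepsilon a_1b_1,\ a_1b_2+a_2b_1,\ 2\varepsilon a_2b_2).
\]

If $k=0$, then $\varepsilon=1$. The vectors $a$ and $b$ are bounded, and $H_t$ extends holomorphically to $t=0$. So both $s(F_t)$ and $\zeta(F_t)$ are bounded.

If $k>0$, then $m=1$, and by \eqref{eq:szeta} it suffices to bound $s(H_t)\,\delta w$. Multiplying out gives
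\begin{equation}\label{eq:pole}
\delta w=\Bigl(2(A_0B_1-A_1B_0),\ \frac{A_0B_2-A_2B_0}{\varepsilon^2},\ 2(A_1B_2-A_2B_1)\Bigr)
=O(|\varepsilon|^{-2}).
\end{equation}
To estimate $s(H_t)$, integrate \eqref{eq:s} over the loop $\kappa(\alpha)=(\exp(-i\alpha),\exp(i\alpha))$, $0\le\alpha\le2\pi$:
\[
4\pi i\,s(H_t)=\int_{H_t\circ\kappa}\vartheta .
\]
We have $\nu_t(\kappa(\alpha))=(\varepsilon\exp(-2i\alpha),1,\varepsilon\exp(2i\alpha))$. So $H_t\circ\kappa$ is a loop of length $O(|\varepsilon|)$ in a fixed coordinate ball about $\Phi_0(0,1,0)$. In these coordinates, subtract from $\vartheta$ the form with constant coefficients that agrees with it at one point of the loop. The integral does not change, and the new form is $O(|\varepsilon|)$ along the loop. Hence $s(H_t)=O(|\varepsilon|^2)$. Together with \eqref{eq:pole}, this gives the bound.
\end{proof}

\begin{proposition}\label{prop:linear}
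Let $G:V\to\hY$ lift a rational curve of degree $m$, and let $R$ be a connected component of
\[
\{(w,F)\in V\times Q:\ G(w)=e(F)\}.
\]
Then there is a linear form $\phi$ on $\C^2$ with $s(F)^{2/m}=\phi(w)$ for all $(w,F)\in R$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:ds}, $R$ is \'etale over $V$. So $R$ is a smooth irreducible surface with local coordinates $w=(u,v)$. The function $\phi=s^{2/m}$ and its partial derivatives $\phi_u,\phi_v$ are regular on $R$. Since $2/m-1=2-m$ for $m=1,2$, the identity \eqref{eq:ds} gives
\begin{equation}\label{eq:phiu}
m\,\phi_u=\Omega\bigl(s^{2-m}\zeta,\ \partial_uG\bigr).
\end{equation}
By \eqref{eq:weights}, $\C^*$ acts on $R$ by $(w,F)\mapsto(\lambda^{2/m}w,\lambda\cdot F)$, and $u,v,\phi$ all have weight $2/m$. Hence $\phi_u$ and $\phi_v$ are invariant, and $\phi=u\phi_u+v\phi_v$.

Suppose that $\phi_u$ is not constant. Then it is nonconstant on some irreducible curve in $R$, and has a pole on the smooth projective model of that curve. This gives an arc $(w_t,F_t)$ in $R$ along which $\phi_u\to\infty$. After a base change of degree two, there is an integer $j$ such that $t^{-2j}w_t$ converges in $V$. Acting by $\lambda=t^{-jm}$, which does not change $\phi_u$, we may assume that $w_t$ itself converges in $V$. Then $e(F_t)=G(w_t)$ converges in $\hY$. By Lemma~\ref{lem:bound}, the right side of \eqref{eq:phiu} is bounded along the arc, a contradiction.

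Thus $\phi_u$ is constant. The same argument applies to $\phi_v$, so $\phi=u\phi_u+v\phi_v$ is linear.
\end{proof}

\section{The global contact vector field}\label{sec:field}

We first show that every divisor is met transversally by a curve of degree $m$.

\begin{lemma}\label{lem:test}
Let $E\subsetneq Y$ be Zariski closed, and let $E_1$ be an irreducible component of $E$ of codimension one. Then some rational curve of degree $m$ meets $E_1$ transversally at a smooth point of $E$.
\end{lemma}
\begin{proof}
The twistor fibre through a point of $E_1$ is very free. It therefore has a deformation that still passes through this point and is not contained in $E_1$. All twistor fibres are homologous, so $E_1\cdot[C]>0$.

We claim that some free curve $\gamma_0$ of degree $m$ satisfies $E_1\cdot[\gamma_0]>0$. If $m=2$, take $\gamma_0=f_0$. If $m=1$, let $\gamma_1$ be a curve of degree one through $z$. It is free because $z$ is very general. Define the conjugate curve by
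\[
\gamma_2[u:v]=\sigma(\gamma_1[\bar u:\bar v]).
\]
This map is holomorphic, and $\gamma_2^*T_Y$ has the same splitting type as $\gamma_1^*T_Y$. So $\gamma_2$ is also free of degree one. Since $\varpi\sigma=\varpi$ and conjugation reverses the orientation of $\Pp^1$, the class $[\gamma_1]+[\gamma_2]$ lies in the kernel of $\varpi_*:H_2(Y,\mathbb R)\to H_2(X,\mathbb R)$. By the Gysin sequence, this kernel is spanned by $[C]$. Comparing degrees gives
\[
[\gamma_1]+[\gamma_2]=[C].
\]
Hence one of $\gamma_1,\gamma_2$ can serve as $\gamma_0$.

Let $\mathcal H$ be the connected component of $\gamma_0$ in the space of free curves. By (C), the evaluation map $\mathcal H\times\Pp^1\to Y$ is a submersion. The preimage of $\Sing E$ has codimension at least two, so it does not dominate $\mathcal H$. The preimage of $E_1\setminus\Sing E$ is a smooth hypersurface, and by generic smoothness it is transverse to $\{\gamma\}\times\Pp^1$ for general $\gamma\in\mathcal H$. A general $\gamma$ thus avoids $\Sing E$ and is transverse to $E_1$. It meets $E_1$ because $E_1\cdot[\gamma]>0$.
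\end{proof}

\begin{proposition}\label{prop:descent}
There is a section $h\in H^0(Y,L)$ which, as a function on $\hY$, satisfies $h\circ e=s^2$.
\end{proposition}
\begin{proof}
Put $P=\{s=1\}\subset Q$; it contains $F_0$. By \eqref{eq:weights}, the action of $\C^*$ identifies $\C^*\times P$ with the dense open set $\{s\ne0\}$. So $P$ is irreducible, has dimension $2n+1$, and dominates $Y$. Let $\Sigma$ be the Zariski closure of $e(P)$ in $\hY$. It is irreducible, and $\Sigma\to Y$ is dominant and generically finite. Choose a dense Zariski-open set $U\subset Y$ such that the part $\Sigma_U$ of $\Sigma$ over $U$ is finite \'etale over $U$ and is contained in $e(P)$. The covering $\Sigma_U\to U$ is connected. Put $E=Y\setminus U$.

Let $\gamma$ be a rational curve of degree $m$ that meets $U$, and let $G$ be a lift. We claim that the covering becomes trivial over $\gamma^{-1}(U)$. For $q\in\gamma^{-1}(U)$, any point of $\Sigma_U$ over $\gamma(q)$ has the form $G(w)=e(F)$, with $[w]=q$ and $F\in P$. Apply Proposition~\ref{prop:linear} to the component containing $(w,F)$. It gives a linear form $\phi$ with $\phi(w)=1$, such that $G$ maps a neighbourhood of $w$ in the affine line $\{\phi=1\}$ into $e(P)$. Hence $G$ maps this whole line into $\Sigma$. In other words,
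\begin{equation}\label{eq:sheet}
\phi^{-m}G:\Pp^1\dashrightarrow\Sigma
\end{equation}
is a rational lift of $\gamma$ through the chosen point. It is regular on $\gamma^{-1}(U)$, since $\Sigma_U\to U$ is finite. Every point of the pulled-back covering thus lies on a section, which proves the claim.

Apply the claim to the curves of Lemma~\ref{lem:test}. For each component of $E$ of codimension one, we find that a small loop around it acts trivially on the sheets of $\Sigma_U$. The conjugates of these loops generate $\pi_1(U)$, because $Y$ is simply connected. So the connected covering $\Sigma_U\to U$ has a single sheet. This means that $\Sigma_U=\{h=1\}$ for a nowhere vanishing regular section $h$ of $L|_U$.

By \eqref{eq:sheet}, $h\circ G=\phi^m$ is a polynomial for each curve of Lemma~\ref{lem:test}. Hence $h$ has no pole along any divisor in $E$, and it extends to a section of $L$ on $Y$. Finally, $h\circ e=s^2$ holds at the points of $P$ lying over $U$. By \eqref{eq:weights} and density, it holds on all of $Q$.
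\end{proof}

\begin{corollary}\label{cor:flow}
There is a holomorphic vector field $\xi$ on $Y$ whose flow $\psi_t$ preserves $D$ and satisfies
\begin{equation}\label{eq:flow}
\psi_t(f[u:v])=f[u+t\,s(F)v:v]
\end{equation}
for every $t\in\C$ and every conic $f\in Q$ with lift $F$.
\end{corollary}
\begin{proof}
Define a vector field $\hat\xi$ on $\hY$ by $\Omega(\hat\xi,\cdot)=dh$. It preserves $\Omega$. It is invariant under scaling, since $h$ and $\Omega$ are both homogeneous of degree one. It therefore preserves $\vartheta$, which is the contraction of $\Omega$ with the generator of scaling. So $\hat\xi$ descends to a vector field $\xi$ on $Y$ preserving $D$.

Proposition~\ref{prop:descent} and \eqref{eq:ds} give $e^*dh=2s\,ds=\Omega(s\zeta,de(\cdot))$. As $e$ is \'etale, it follows that $\hat\xi(e(F))=s(F)\zeta(F)$ for all $F\in Q$. Replacing $F(u,v)$ by $F(u+cv,v)$ does not change $s$, and we obtain
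\[
\hat\xi(F(c,1))=s(F)\,\partial_uF(c,1)\qquad(c\in\C).
\]
Integration gives \eqref{eq:flow} for $v\ne0$, and the case $v=0$ follows by continuity.
\end{proof}

\section{Geodesic symmetries and the classification}\label{sec:symmetry}

\begin{proposition}\label{prop:symmetry}
There is an isometry of $X$ that fixes $x=\varpi(z)$ and acts as $-1$ on $T_xX$.
\end{proposition}
\begin{proof}
The maps $\psi'_t=\sigma\psi_{\bar t}\,\sigma$ form the flow of a second holomorphic vector field $\xi'$ preserving $D$. Identify $C$ with $\Pp^1$ by $f_0$. By \eqref{eq:flow} and \eqref{eq:real}, the flows $\psi_t$ and $\psi'_t$ preserve $C$ and act on it by the matrices
\[
M_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
M'_t=\begin{pmatrix}1&0\\-t&1\end{pmatrix}.
\]
Both flows therefore act on the normal bundle $N=N_{C/Y}$. Fix an isomorphism $N\simeq\OO(1)^{\oplus2n}$, and let $\mathrm{SL}_2(\C)$ act on $N$ through its natural action on each summand. We claim that $\psi_t$ and $\psi'_t$ act on $N$ as $M_t$ and $M'_t$.

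Let $\eta$ be a section of $N$ vanishing at $z=[1:0]$. Its components are multiples of the linear form $v$, so $M_t$ fixes $\eta$. Since $H^1(T_C(-z))=0$, the section $\eta$ lifts to a section of $T_Y|_C$ vanishing at $z$. It is thus the normal part of the initial velocity of a path $f_r$ in $Q$ starting at $f_0$. By \eqref{eq:flow}, $\psi_t\circ f_r=f_r\circ M_{t\,s(F_r)}$. Differentiating at $r=0$ and working modulo $T_C$ gives $d\psi_t\circ\eta=\eta\circ M_t$. So $\psi_t$ also fixes $\eta$. These sections $\eta$ span $N$ away from $z$, and hence the actions of $\psi_t$ and $M_t$ on $N$ coincide.

Conjugating by $\sigma$, we see that $\psi'_t$ fixes every section of $N$ vanishing at $\sigma z=[0:1]$. The components of such a section are multiples of $u$, so $M'_t$ fixes it too. The claim for $\psi'_t$ follows in the same way.

Let $\chi_t$, for real $t$, be the flow of $\xi+\xi'$. It preserves $C$ and $D$, and it commutes with $\sigma$. Infinitesimal actions on $N$ add, so $\chi_t$ acts on $N$ as
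\[
\exp\begin{pmatrix}0&t\\-t&0\end{pmatrix}.
\]
For $t=\pi$ this matrix is $-I$, which fixes $C$ pointwise and acts as $-1$ on the fibres of $\OO(1)$. By (B), $\chi_\pi$ covers an isometry of $X$. This isometry fixes $x$. Its differential there is $-1$, because $d\varpi$ identifies $N_z$ with $T_xX$ as a real vector space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The covariant derivative $\nabla\mathrm{Rm}$ of the curvature is a tensor of order five that is invariant under isometries. By Proposition~\ref{prop:symmetry}, it equals its own negative at $\varpi(z)$ for every very general $z\in Y$. These points are dense by Baire's theorem, so $\nabla\mathrm{Rm}=0$ on $X$.

The manifold $X$ is simply connected, since $Y$ is simply connected and the fibres of $\varpi$ are connected. Being compact and locally symmetric, $X$ is a symmetric space by Cartan's theorem. It is irreducible, as is every quaternionic--K\"ahler manifold of nonzero scalar curvature \cite[Theorem~14.45]{Besse87}, and so its invariant metric is unique up to a positive factor. Hence $(X,g)$ is homothetic to a Wolf space.
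\end{proof}

\end{document}
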